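\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\E{\mathsf{E}}
\def\SL{\mathrm{SL}}
\def\Lip{\mathrm{Lip}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\La{\Lambda}

\title{On Larcher's bound and Moser's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center} Annotation. \end{center}

{\it\small
We show that every large prime $p$ has a numerator $a$ for which the partial
quotients of $a/p$ add up to $O(\log p\cdot\log\log\log p)$. Hence there is a
planar lattice rule with $p$ nodes whose discrepancy is optimal up to a triple
logarithm. The main tool is a trilinear estimate: the middle of the continued
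fraction of $a/p$ is independent of its two outer parts taken together, even
when they obey very restrictive conditions. The recently announced proof of
Zaremba's conjecture would give the bound $O(\log p)$, but we show that its key
step is incorrect. Apart from that announcement, our result is, as far as we
know, the first improvement of the order of Larcher's bound
$O(\log p\cdot\log\log p)$ from 1986.
}

\section{Introduction}

For coprime integers $0<a<q$ write $a/q=[0;c_1,\dots,c_s]$, $c_s\ge2$, and put
\[
 S(a)=c_1+\dots+c_s .
\]
Zaremba \cite{Zar} asked whether every $q$ has a numerator with
$\max_j c_j=O(1)$. A weaker conjecture, ascribed to Moser (see \cite{Lar2}),
says that
\begin{equation}\label{f:Moser}
 \min_{(a,q)=1}S(a)=O(\log q).
\end{equation}
Both questions come from the lattice rules of Korobov \cite{Kor}, and
\eqref{f:Moser} is all that the discrepancy problem requires. Indeed, the set
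$X(a,q)=\{(j/q,\{aj/q\})\}_{0\le j<q}$ satisfies (see \cite{Lar,Lar2})
\begin{equation}\label{f:disc}
 \mathrm{Disc}\,X(a,q)\ll S(a)/q,
\end{equation}
while by Schmidt's theorem \cite{Sch} no $q$ points in the square have
discrepancy of smaller order than $\log q/q$. Bourgain and Kontorovich
\cite{BK} proved both conjectures for almost all $q$. For an individual
denominator the classical result is due to Larcher \cite{Lar}.

\begin{theorem}\label{t:Larcher}
For every large prime $p$ there is $a$ with $S(a)\ll\log p\cdot\log\log p$.
\end{theorem}

This bound describes a typical numerator: almost all $a$ have
$S(a)\sim\frac{12}{\pi^2}\log p\cdot\log\log p$, see \cite{Ruk,ABH}. To do
better one has to find exceptional numerators.

Moshchevitin, Murphy and Shkredov \cite{MMS2} used growth in $\SL_2(\F_p)$ to
prescribe the beginning and the end of the expansion simultaneously. This gives
$\max_j c_j\ll\log p/\log\log p$, but for a smaller bound their method leaves
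an uncontrolled block in the middle. Shkredov \cite{Sh} proposed a Diophantine
argument for this block. From it he deduced
$S(a)\ll\log p\cdot\sqrt{\log\log p}$, and even Zaremba's conjecture for
primes. Zhang \cite{Zh} carried the same framework over to all $q$. In
Section~\ref{sec:app} we show that the conclusion drawn in \cite{Sh} about the
middle block is false. We therefore regard \eqref{f:Moser} as open, and we use
no result of \cite{Sh} or \cite{Zh}.

Our main theorem is the following.

\begin{theorem}\label{t:main}
Let $p$ be a sufficiently large prime and $(\log\log p)^9\le M\le\log p$. Then
there are at least $\frac1{20}\,p^{1-10/M}$ numerators $a$ such that
\begin{equation}\label{f:main}
 S(a)\le50\log p\cdot\log M
 \qquad\mbox{and}\qquad
 \sum_{j\,:\,c_j>M+2}c_j\le5\log p .
\end{equation}
\end{theorem}

Taking the smallest admissible $M$ and using \eqref{f:disc}, we get

\begin{corollary}\label{c:main}
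For every sufficiently large prime $p$ there is $a$ with
\[
 S(a)\le450\log p\cdot\log\log\log p,
 \qquad
 \mathrm{Disc}\,X(a,p)\ll\frac{\log p\cdot\log\log\log p}{p}.
\]
\end{corollary}

Let us be clear about the limits of this result. We prove neither Zaremba's
conjecture nor \eqref{f:Moser}, and we treat prime denominators only. A correct
proof of either conjecture would supersede Corollary~\ref{c:main}.

Theorem~\ref{t:main} rests on our second result. Let $X$ be the space of
unimodular lattices in $\R^2$ with its invariant probability measure $\mu$. For
$a\in\F_p$ put
\[
 \La_a=p^{-1/2}\{(x,y)\in\Z^2:\ y\equiv ax\ (\mathrm{mod}\ p)\}\in X .
\]
The shape of $\La_a$ encodes the middle partial quotients of $a/p$. Write
$\bar a$ for the inverse of $a$ modulo $p$. We call a function
$f:\F_p\to[-1,1]$ {\it $N$--regular} if
\[
 \sum_{a\in\F_p}|f(a+1)-f(a)|\le p/N ,
\]
and we call a set $N$--regular if its characteristic function is. The norm
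$\|\cdot\|_{\Lip}$ is defined in \eqref{f:Lip}.

\begin{theorem}\label{t:tri}
There is an absolute constant $c>0$ with the following property. Let $p$ be a
sufficiently large prime and $\exp(\log^{3/4}p)\le N\le p^{1/10}$. Let $f,g$ be
$N$--regular functions, and let $h:X\to[-1,1]$ satisfy $\int h\,d\mu=0$ and
$\|h\|_{\Lip}\le N^{1/1000}$. Then
\begin{equation}\label{f:tri}
 \Big|\sum_{a\in\F_p^*}f(a)\,g(\bar a)\,h(\La_a)\Big|
 \le p\exp\left(-\frac{c\,\log^3N}{(\log p\cdot\log\log p)^2}\right).
\end{equation}
\end{theorem}

Fouvry, Kowalski and Michel \cite{FKM} proved that the Hecke points $\La_a$ do
not correlate with trace functions. Our weight $f(a)g(\bar a)$ need not have
any algebraic structure. Sums of $f(a)g(\bar a)$ without the third factor were
studied in \cite{MMS1,MMS2,Zh} and by Kim and Lee \cite{KL}, who deduced a
central limit theorem for fixed denominators. In such a theorem the middle
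block is negligible. For $S(a)$ it is not, since a single partial quotient can
exceed the sum of all the others.

Let us describe the proof of Theorem~\ref{t:tri}. The sum in \eqref{f:tri} is
unchanged by the substitution $a\to na$. If it is large, then H\"older's
inequality gives very many large sums of the same type, in which $h$ is
replaced by a product of its Hecke translates. We take the multipliers $n$
among the divisors of one number $R$, so that all these products live on one
congruence cover of $X$ of small degree. Each factor gets a prime divisor of
$R$ of its own, and this makes the products almost orthogonal. Finally, a trace
computation shows that so many almost orthogonal functions cannot all give a
large sum.

Several ingredients have predecessors. Averaging over a symmetry before using a
spectral gap is the method of Venkatesh \cite{Ven}. Comparing a multiplicity
with a trace goes back to Sarnak and Xue \cite{SX}, and raising inner products
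to a high power to Welch \cite{Wel}. Theorem~\ref{t:tri} passes from pairwise
to joint independence, a theme of the theory of joinings \cite{JR}. The plan of
bounding the outer partial quotients and applying Larcher's averaging to the
middle ones is that of \cite[Section 5.2]{Sh}; Theorem~\ref{t:tri} is what
justifies this averaging.

Throughout, $p$ is a sufficiently large prime, $L=\log p$, and logarithms are
natural. The constants in $\ll$ and $O(\cdot)$ are absolute, except in
Section~\ref{sec:app}. The symbol $\E$ denotes the average over a finite set,
and $A^{-1}=\{\bar a:\ a\in A,\ a\ne0\}$.

\section{Preliminary results}\label{sec:prel}

\subsection{Continued fractions}

The following facts can be found in \cite{Khi}. Let $k_j/q_j$, $j\ge0$, be the
convergents to $\alpha=[0;c_1,c_2,\dots]$. Then
\begin{equation}\label{f:quality}
 c_{j+1}\le\frac1{q_j|q_j\alpha-k_j|}\le c_{j+1}+2 .
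\end{equation}
By Legendre's criterion, a reduced fraction $k/x$ with
$|\alpha-k/x|<1/(2x^2)$ is a convergent. Since $q_{j+2}\ge2q_j$, we have
\begin{equation}\label{f:steps}
 |\{j:\ t\le q_j<t'\}|\le3\log(t'/t)+2,\qquad 1\le t\le t'.
\end{equation}
A {\it cylinder} is the open interval determined by given $c_1,\dots,c_j$. Its
ends have denominators $q_j$ and $q_j+q_{j-1}$, and its length is at most
$q_j^{-2}$. At most two cylinders have the same pair $(q_{j-1},q_j)$. For an
integer $k\ge1$, the part of the cylinder where $c_{j+1}\ge k$ is an interval
of relative length
\begin{equation}\label{f:tail}
 \frac{q_j+q_{j-1}}{kq_j+q_{j-1}}\in\Big[\frac1k,\frac2k\Big].
\end{equation}

\subsection{Inverses of regular sets}

The next lemma is \cite[Lemma 4]{MMS2}, see also \cite[Proposition 7]{MMS1}.
It is proved by the method of Bourgain and Gamburd \cite{BG}.

\begin{lemma}\label{l:MMS}
There is an absolute constant $\kappa_0\in(0,1]$ such that for all
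$A,B\subseteq\F_p$ and all integers $1\le H\le\sqrt p$ the equation
$(a+2j)(b+2j)=1$, where $a\in A$, $b\in B$, $1\le j\le H$, has
\[
 \frac{H|A||B|}{p}+O\big(\sqrt{|A||B|}\,H^{1-\kappa_0}\big)
\]
solutions.
\end{lemma}

\begin{corollary}\label{c:bil}
Let $\kappa=\kappa_0/2$ and $1\le N\le p^{1/10}$. If $A,B$ are $N$--regular
sets, then
\[
 |A\cap B^{-1}|=\frac{|A||B|}{p}+O(pN^{-\kappa}).
\]
\end{corollary}
\begin{proof}
Apply Lemma~\ref{l:MMS} with $H=\lceil\sqrt N\rceil$. A shift by $2j\le2H$
changes $A$ and $B$ in at most $2Hp/N$ elements each.
\end{proof}

\subsection{Lattices with a level structure}

Let $G=\SL_2(\R)$, and let $\|\cdot\|$ be the operator norm. For a square--free
$R$ let $X_R$ be the space of pairs $z=(\La,\La')$, where $\La\in X$ and
$\La'\subseteq\La$ is a sublattice of index $R$. Thus
$X_R\cong G/\Gamma_0(R)$ covers $X=X_1$ with degree at most $R^2$. We write
$\mu$ for the invariant probability measure on any $X_R$, and
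\begin{equation}\label{f:Lip}
 \|\Phi\|_{\Lip}=\sup_z|\Phi(z)|
 +\sup_{z,\ \gamma\in G\setminus\{1\}}
 \frac{|\Phi(\gamma z)-\Phi(z)|}{\|\gamma-1\|}.
\end{equation}

For $n\mid R$ there is exactly one lattice $\La^{(n)}\supseteq\La'$ of index
$n$ in $\La$. Put $d_n=\mathrm{diag}(1/n,1)$ and
\[
 \sigma_n(z)=(d_n\La^{(n)},d_n\La')\in X_{R/n},
 \qquad
 \pi_n(z)=d_n\La^{(n)}\in X .
\]
We have $\sigma_n(\gamma z)=d_n\gamma d_n^{-1}\sigma_n(z)$. Therefore
$\sigma_n$ and $\pi_n$ preserve $\mu$, and
\begin{equation}\label{f:Lip_pi}
 \|h\circ\pi_n\|_{\Lip}\le n\|h\|_{\Lip}.
\end{equation}
For a prime $\ell\nmid R$ the Hecke operator on $X_R$ is
\[
 T_\ell\Phi(\La,\La')=\frac1{\ell+1}\sum_{[\La:\Delta]=\ell}
 \Phi\big(\ell^{-1/2}\Delta,\ \ell^{-1/2}(\Delta\cap\La')\big).
\]
It commutes with $G$. We need two classical estimates, both uniform in $R$.

\begin{lemma}\label{l:gap}
Let $\Phi\in L^2(X_R)$ be real and $\int\Phi\,d\mu=0$. Then for any prime
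$\ell\nmid R$ and any $\gamma\in G$
\begin{equation}\label{f:Hecke}
 \|T_\ell\Phi\|_2\le2\ell^{-1/4}\|\Phi\|_2,
\end{equation}
\begin{equation}\label{f:mixing}
 \Big|\int\Phi(\gamma z)\Phi(z)\,d\mu(z)\Big|
 \ll\|\gamma\|^{-1/3}\|\Phi\|_{\Lip}^2 .
\end{equation}
\end{lemma}

Inequality \eqref{f:Hecke} is the exponent $1/4$ towards the Ramanujan
conjecture \cite{GJ}, see also \cite{COU}. Inequality \eqref{f:mixing} follows
from Selberg's bound $\lambda_1\ge3/16$ \cite{Sel} and the usual decay of
matrix coefficients, see \cite[Section 9.1]{Ven}.

\section{On Hecke points with a level structure}\label{sec:Hecke}

\subsection{Equidistribution along short intervals}

Let $R<p$ be square--free, and let
$\La_\infty=p^{-1/2}(p\Z\times\Z)$. For $a\in\F_p\cup\{\infty\}$ define
$\xi_a=(\La_a,\La_a')\in X_R$, where $\La_a'$ consists of the vectors
$p^{-1/2}(x,y)\in\La_a$ with $R\mid x$. Put
\[
 \gamma_+=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad
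 \gamma_-=\begin{pmatrix}1&R\\0&1\end{pmatrix}.
\]
Both matrices preserve the condition $R\mid x$. Hence for $a,b\in\F_p$ and
$n\mid R$, with the convention $1/0=\infty$,
\begin{equation}\label{f:equiv}
 \gamma_+\xi_a=\xi_{a+1},\qquad
 \gamma_-\xi_{1/b}=\xi_{1/(b+R)},\qquad
 \pi_n(\xi_a)=\La_{na}.
\end{equation}

\begin{lemma}\label{l:points}
For any function $\Phi$ on $X_R$ with $\|\Phi\|_{\Lip}<\infty$,
\[
 \frac1{p+1}\sum_{a\in\F_p\cup\{\infty\}}\Phi(\xi_a)
 =\int\Phi\,d\mu+O\big(Rp^{-1/10}\|\Phi\|_{\Lip}\big).
\]
\end{lemma}
\begin{proof}
We may assume that $\int\Phi\,d\mu=0$. The left--hand side is $T_p\Phi(z_0)$,
where $z_0=(\Z^2,R\Z\times\Z)$, and $\|T_p\Phi\|_{\Lip}\le\|\Phi\|_{\Lip}$. For
small $\eps$ the set $\{\gamma z_0:\|\gamma-1\|\le\eps\}$ has measure
$\gg\eps^3R^{-2}$. Averaging over it and using \eqref{f:Hecke}, we get
\[
 |T_p\Phi(z_0)|\ll(\eps+R\eps^{-3/2}p^{-1/4})\|\Phi\|_{\Lip}.
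\]
Take $\eps=p^{-1/10}$.
\end{proof}

Let $0<\rho\le1/2$. Fix a Haar measure on $G$ and a probability density $\psi$
supported on $\{\|\gamma-1\|\le\rho\}$, with $\psi(\gamma^{-1})=\psi(\gamma)$,
$\psi\ll\rho^{-3}$ and Lipschitz constant $O(\rho^{-4})$. For $\xi\in X_R$ let
$K(\xi,\cdot)$ be the density, with respect to $\mu$, of the point $\gamma\xi$,
where $\gamma$ has law $\psi$. Explicitly,
\[
 K(\xi,z)=\mathrm{vol}(X_R)\sum_{\gamma\,:\,\gamma\xi=z}\psi(\gamma).
\]
This kernel is symmetric and has integral $1$ in each variable. For an integer
$H\ge1$ put
\[
 D_\pm(\xi,z)=\frac1H\sum_{j=0}^{H-1}K(\gamma_\pm^j\xi,z),
 \qquad
 \Theta_\pm(\xi)=\int|D_\pm(\xi,z)-1|\,d\mu(z).
\]

\begin{lemma}\label{l:short}
We have
\[
 \frac1p\sum_{a\in\F_p\cup\{\infty\}}\Theta_\pm(\xi_a)
 \ll\rho^2+R^2\rho^{-8}H^{-1/6}+R^3H^2\rho^{-1}p^{-1/10}.
\]
\end{lemma}
\begin{proof}
Suppose that $z=(\La,\La')$ and that $\La$ has no nonzero vector shorter than
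$\rho$. Then $\La$ has a basis of length $O(\rho^{-1})$, and it has
$O(\rho^{-2})$ vectors of such length. So its stabilizer contains
$O(\rho^{-4})$ elements of norm $O(1)$, and therefore
$\|K(\cdot,z)\|_{\Lip}\ll R^2\rho^{-8}$. Apply \eqref{f:mixing} to
$K(\cdot,z)-1$. Since $\|\gamma_\pm^j\|\ge\max\{1,|j|\}$, we obtain
\[
 \|D_\pm(\cdot,z)-1\|_1\le\|D_\pm(\cdot,z)-1\|_2\ll R^2\rho^{-8}H^{-1/6}.
\]
The remaining $z$ form a set of measure $O(\rho^2)$, and for them the $L^1$
norm is at most $2$. Thus
\[
 \int\Theta_\pm\,d\mu\ll\rho^2+R^2\rho^{-8}H^{-1/6}.
\]
Further,
$\|K(\gamma\xi,\cdot)-K(\xi,\cdot)\|_1\le\|\psi(\cdot\,\gamma^{-1})-\psi\|_1
\ll\rho^{-1}\|\gamma-1\|$.
Conjugation by $\gamma_\pm^j$, $0\le j<H$, multiplies $\|\gamma-1\|$ by at most
$(RH)^2$. Hence $\|\Theta_\pm\|_{\Lip}\ll R^2H^2\rho^{-1}$, and
Lemma~\ref{l:points} finishes the proof.
\end{proof}

\subsection{A large almost orthogonal family}

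\begin{lemma}\label{l:orth}
Let $Q$ be a product of $\nu$ distinct primes greater than $64$. Let
$\ell_1,\dots,\ell_r\ge P$ be distinct primes not dividing $Q$, and put
$R=Q\ell_1\cdots\ell_r$. Let $h:X\to[-1,1]$ be measurable with
$\int h\,d\mu=0$. For a tuple $\vec n=(n_1,\dots,n_r)$ of divisors of $Q$
define a function on $X_R$ by
\[
 \phi_{\vec n}=\prod_{i=1}^r h\circ\pi_{n_i\ell_i}.
\]
Then for every integer $m\ge1$
\begin{equation}\label{f:orth}
 \Big(\E_{\vec n,\vec n'}
 \langle\phi_{\vec n},\phi_{\vec n'}\rangle^{2m}\Big)^{1/2m}
 \le(3/4)^{\nu r/2m}+2rP^{-1/4}.
\end{equation}
\end{lemma}
\begin{proof}
For $n,n'\mid Q$ consider the function
$\Phi_{n,n'}=(h\circ\pi_n)(h\circ\pi_{n'})$ on $X_Q$, and let $C(n,n')$ be its
integral. Write $\tilde d_k=\sqrt k\,d_k\in G$.

A random point of $X_R$ is the same as a random point $z=(\La,\La')$ of $X_Q$
together with independent uniformly chosen sublattices $\Delta_i\subset\La$ of
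index $\ell_i$. In these terms
\[
 \phi_{\vec n}\phi_{\vec n'}=\prod_{i=1}^r
 \Phi_{n_i,n_i'}\big(d_{\ell_i}\Delta_i,\ d_{\ell_i}(\Delta_i\cap\La')\big).
\]
Given $z$, the factors are independent, and the mean of the $i$--th one is
$T_{\ell_i}(\Phi_{n_i,n_i'}\circ\tilde d_{\ell_i})(z)$. This mean is bounded by
$1$, and by \eqref{f:Hecke} its $L^2$ distance from the constant $C(n_i,n_i')$
is at most $2P^{-1/4}$. Replacing the means by these constants one at a time,
we get
\begin{equation}\label{f:factor}
 \Big|\langle\phi_{\vec n},\phi_{\vec n'}\rangle-\prod_{i=1}^rC(n_i,n_i')\Big|
 \le2rP^{-1/4}.
\end{equation}

Now write $n=ek$, $n'=ek'$, where $e=(n,n')$. Since
$\pi_{ek}=\pi_k\circ\sigma_e$ and $\sigma_e$ preserves $\mu$, we have
$C(n,n')=C(k,k')$. Given $\La$, the sublattices $\La^{(k)}$ and $\La^{(k')}$
are independent. So, with $T_k=\prod_{\ell\mid k}T_\ell$ acting on $L^2(X)$,
\[
 |C(n,n')|
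 =|\langle T_k(h\circ\tilde d_k),\,T_{k'}(h\circ\tilde d_{k'})\rangle|
 \le\prod_{\ell\mid kk'}2\ell^{-1/4}\le\prod_{\ell\mid kk'}2^{-1/2}.
\]
For random $n,n'$ the prime factors of $Q$ divide $kk'$ independently, each
with probability $1/2$. Therefore
\[
 \E_{n,n'}C(n,n')^{2m}\le\E_{n,n'}C(n,n')^2\le(3/4)^\nu .
\]
Together with \eqref{f:factor} and Minkowski's inequality this gives
\eqref{f:orth}.
\end{proof}

A matrix--valued function cannot correlate with most members of such a family.

\begin{lemma}\label{l:trace}
Let $(Z,\mu)$ be a probability space, and let $\mathsf A_z$, $z\in Z$, be a
measurable family of real $p\times p$ matrices with $\|\mathsf A_z\|\le2$. Put
$\mathsf A(\phi)=\int\phi(z)\mathsf A_z\,d\mu(z)$. Then for any finite family
of bounded real functions $\phi_\omega$ and any integer $m\ge1$
\[
 \E_\omega\|\mathsf A(\phi_\omega)\|\le2p^{1/2m}
 \Big(\E_{\omega,\omega'}
 \langle\phi_\omega,\phi_{\omega'}\rangle^{2m}\Big)^{1/4m}.
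\]
\end{lemma}
\begin{proof}
Let
$\tau(\vec z)=\mathrm{tr}(\mathsf A_{z_1}\mathsf A_{z_2}^{\top}\cdots
\mathsf A_{z_{2m-1}}\mathsf A_{z_{2m}}^{\top})$,
so that $|\tau|\le4^mp$. We have
\[
 \|\mathsf A(\phi)\|^{2m}
 \le\mathrm{tr}\big(\mathsf A(\phi)\mathsf A(\phi)^{\top}\big)^m
 =\int_{Z^{2m}}\tau(\vec z)\prod_{i=1}^{2m}\phi(z_i)\,d\mu^{2m}(\vec z).
\]
Average over $\omega$ and apply the Cauchy--Schwarz inequality on $Z^{2m}$:
\[
 \E_\omega\|\mathsf A(\phi_\omega)\|^{2m}
 \le4^mp\,\big\|\E_\omega\phi_\omega^{\otimes2m}\big\|_2
 =4^mp\,\Big(\E_{\omega,\omega'}
 \langle\phi_\omega,\phi_{\omega'}\rangle^{2m}\Big)^{1/2}.
\]
H\"older's inequality completes the proof.
\end{proof}

\section{The proofs of Theorems \ref{t:main} and \ref{t:tri}}\label{sec:proofs}

\subsection{The proof of Theorem \ref{t:tri}}

Put $U=N^{1/1000}$ and $\nu=\lfloor\log U/(4\log L)\rfloor$. Let $r$ be the
least even integer with $\nu r\ge40L$, and let
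\[
 P=U^{1/4r},\qquad m=\lceil8L/\log P\rceil,\qquad
 \rho=U^{-4},\qquad H=\lceil U^{300}\rceil .
\]
Since $\log N\ge L^{3/4}$, we have
\begin{equation}\label{f:r}
 r\ll\frac{L\log L}{\log N}\ll L^{1/4}\log L,
 \qquad
 \log P\gg\frac{L^{1/2}}{\log L}.
\end{equation}
Let $Q$ be the product of the first $\nu$ primes greater than $64$. These
primes are less than $L^2<P$, so $Q\le U^{1/2}$.

For $a\in\F_p^*$ put $F(a)=f(a)g(\bar a)h(\La_a)$, and let
$\eta=|\E_aF(a)|$. Let $n$ run over the divisors of $Q$ and $\ell$ over the
primes in $[P,2P]$. Multiplication by $n\ell$ permutes $\F_p^*$. As $r$ is
even, H\"older's inequality gives
\begin{equation}\label{f:Holder}
 \eta^r\le\E_a\big(\E_{\ell}\E_nF(n\ell a)\big)^r
 =\E_{\vec\ell}\ \E_{\vec n}\ \E_a\prod_{i=1}^rF(n_i\ell_ia).
\end{equation}
By \eqref{f:r}, the tuples $\vec\ell$ with a repeated entry contribute at most
$P^{-1/2}$. Fix a tuple with distinct entries and put
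\[
 R=Q\ell_1\cdots\ell_r\le U^{1/2}(2P)^r\le U .
\]
Write $e_i=n_i\ell_i$. By \eqref{f:equiv},
\[
 \prod_{i=1}^rF(e_ia)=f_{\vec n}(a)\,g_{\vec n}(\bar a)\,\phi_{\vec n}(\xi_a),
 \qquad
 f_{\vec n}(a)=\prod_{i=1}^rf(e_ia),\quad
 g_{\vec n}(b)=\prod_{i=1}^rg(\bar e_ib),
\]
where $\phi_{\vec n}$ is as in Lemma~\ref{l:orth}. Each $e_i$ divides $R$, so
$\bar e_iR$ is congruent to the integer $R/e_i\le R$. The regularity of $f$ and
$g$ now implies
\begin{equation}\label{f:reg}
 \sum_a|f_{\vec n}(a+1)-f_{\vec n}(a)|\le\frac{rRp}N,
 \qquad
 \sum_b|g_{\vec n}(b+R)-g_{\vec n}(b)|\le\frac{rRp}N .
\end{equation}
By \eqref{f:Lip_pi} we have $\|\phi_{\vec n}\|_{\Lip}\le U^3$, and hence
\begin{equation}\label{f:smooth}
 \phi_{\vec n}(\xi_a)=\int\phi_{\vec n}(z)K(\xi_a,z)\,d\mu(z)+O(U^{-1}).
\end{equation}

For $z\in X_R$ define a nonnegative matrix indexed by $u,v\in\F_p$:
\[
 \mathsf B_z(u,v)=\frac1{H^2}\sum_{a\in\F_p^*}\ \sum_{i,j=0}^{H-1}
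 K(\xi_a,z)\,\mathbf 1_{\{a=u+i,\ \bar a=v+Rj\}}.
\]
It does not depend on $\vec n$. Since $HrR/N\le U^{-1}$, formulae \eqref{f:reg}
and \eqref{f:smooth} give
\begin{equation}\label{f:matrix}
 \E_a\prod_{i=1}^rF(e_ia)
 =\frac1p\sum_{u,v}f_{\vec n}(u)g_{\vec n}(v)
 \int\phi_{\vec n}(z)\mathsf B_z(u,v)\,d\mu(z)+O(U^{-1}).
\end{equation}

By \eqref{f:equiv}, the sum of the row $u$ of $\mathsf B_z$ is at most
$D_+(\xi_u,z)$, and the sum of the column $v$ is at most $D_-(\xi_{1/v},z)$.
Let $\mathsf A_z$ be obtained from $\mathsf B_z$ by replacing with zeros all
rows and all columns whose sum exceeds $2$. By Schur's test,
$\|\mathsf A_z\|\le2$. If $D>2$, then $D\le2|D-1|$. So Lemma~\ref{l:short}
yields
\begin{align*}
 \frac1p\int\sum_{u,v}(\mathsf B_z-\mathsf A_z)(u,v)\,d\mu(z)
 &\le\frac2p\sum_{a\in\F_p\cup\{\infty\}}
 \big(\Theta_+(\xi_a)+\Theta_-(\xi_a)\big)\\
 &\ll U^{-8}+U^{-16}+U^{607}p^{-1/10}\ll U^{-1},
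\end{align*}
because $p^{1/10}\ge N=U^{1000}$. All three functions in \eqref{f:matrix} are
bounded by $1$. Thus we may replace $\mathsf B_z$ by $\mathsf A_z$ there, and
\[
 \E_a\prod_{i=1}^rF(e_ia)\le\|\mathsf A(\phi_{\vec n})\|+O(U^{-1}).
\]

We have $8L\le m\log P\le9L$ and $\nu r\ge40L$. Hence $p^{1/2m}\le P^{1/16}$
and $(3/4)^{\nu r/2m}\le P^{-1/2}$. By Lemmas~\ref{l:trace} and~\ref{l:orth}
and by \eqref{f:r},
\[
 \E_{\vec n}\|\mathsf A(\phi_{\vec n})\|
 \le2P^{1/16}\big(P^{-1/2}+2rP^{-1/4}\big)^{1/2}\le P^{-1/17}.
\]
This holds for every tuple $\vec\ell$ with distinct entries. Returning to
\eqref{f:Holder}, we find $\eta^r\le P^{-1/20}$, that is,
\[
 \eta\le\exp\Big(-\frac{\log U}{80r^2}\Big).
\]
In view of \eqref{f:r} this is \eqref{f:tri}. \hfill$\Box$

\subsection{The proof of Theorem \ref{t:main}}

Put
\[
 N=\exp(L/\log^2L),\qquad Y=N^{1/10000},\qquad
 t_0=\sqrt p/N,\qquad t_1=\sqrt p/Y .
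\]
For this $N$ the right--hand side of \eqref{f:tri} is $p\exp(-cL/\log^8L)$.

\medskip
{\it The outer partial quotients.}
Let $\mathcal A_0$ be the union of those cylinders with $q_{k-1}<t_0\le q_k$
for which
\[
 \max_{q_j<t_0}c_{j+1}\le M
 \qquad\mbox{and}\qquad
 \sum_{q_j<t_0}c_{j+1}\le12L\log M .
\]
Let $\mathcal A_1\subseteq\mathcal A_0$ be the union of those cylinders with
$q_{k-1}<t_1\le q_k$ for which, in addition,
\[
 \sum_{t_0\le q_j<t_1}c_{j+1}\le L .
\]
Denote the Lebesgue measures of these sets by $\beta$ and $\beta_1$. We claim
that
\begin{equation}\label{f:beta}
 \beta\ge\tfrac12\,p^{-5/M},\qquad\beta_1\ge\beta/2 .
\end{equation}

To see this, choose $c_1,c_2,\dots$ one after another until the denominator
reaches $t_0$. Give each of them its conditional Lebesgue law, conditioned
further on being at most $M$. By \eqref{f:steps} there are at most $2L$ steps.
By \eqref{f:tail} each conditioning event has probability at least $1-2/M$, and
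each chosen number has mean at most $3\log M$. By Markov's inequality we end in
a cylinder of $\mathcal A_0$ with probability at least $1/2$. The probability
of any cylinder is at most $(1-2/M)^{-2L}\le p^{5/M}$ times its length. This
proves the first inequality.

Inside a cylinder of $\mathcal A_0$ there are $O(\log N)$ indices with
$t_0\le q_j<t_1$. For each of them $\min\{c_{j+1},2L\}$ has conditional mean
$O(\log L)$. So the condition defining $\mathcal A_1$ fails with probability
$O(L^{-1}\log N\log L)=o(1)$, which proves the second inequality.

Let $A_i=\{a:\ a/p\in\mathcal A_i\}$, $i=0,1$. All the partial quotients
involved are at most $L$, so $\mathcal A_i$ consists of $O(Lt_i^2)$ intervals.
Therefore $A_0$ is $N$--regular, $A_1$ is $Y$--regular, and
\[
 |A_0|=\beta p+O(p/N),\qquad|A_1|=\beta_1p+O(p/Y).
\]
Since $M\ge\log^9L$, inequality \eqref{f:beta} shows that $Y^{-\kappa}$ and
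$\exp(-cL/\log^8L)$ are both $o(\beta^2)$. By Corollary~\ref{c:bil},
\begin{equation}\label{f:counts}
 |A_0\cap A_0^{-1}|=(1+o(1))\beta^2p,
 \qquad
 |A_1\cap A_1^{-1}|\ge(\tfrac14-o(1))\beta^2p .
\end{equation}

\medskip
{\it The middle partial quotients.}
Let $\chi(x)=\max\{0,\min\{1,2-|x|\}\}$, and put
\[
 w(x,y)=\min\Big\{2L,\frac1{|xy|}\Big\}\,\chi(xy)\,\chi(x/Y)\,\chi(y/Y),
\]
\[
 W(\La)=\sum_{v\in\La\ \mathrm{primitive}}w(v),
 \qquad h_0=\min\{1,W/L\}.
\]
For $1/(2L)\le\eps\le2$ the region $|xy|\le\eps$, $|x|,|y|\le2Y$ has area
$O(\eps\log Y)$. By Siegel's mean value formula \cite{Sie},
\[
 \int h_0\,d\mu\le\frac1{\zeta(2)L}\int_{\R^2}w
 \ll\frac{\log Y\log L}L=o(1).
\]
The function $w$ has Lipschitz constant $O(L^2Y)$ and is supported on vectors
of length $O(Y)$. A unimodular lattice has $O(Y^2)$ primitive vectors of such
length, because the angle between any two of them is $\gg Y^{-2}$. Hence
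$\|h_0\|_{\Lip}\ll L^2Y^4=o(N^{1/1000})$.

Apply Theorem~\ref{t:tri} to $h=h_0-\int h_0\,d\mu$, with $f$ and $g$ equal to
the characteristic function of $A_0$. Using \eqref{f:counts}, we obtain
\[
 \sum_{a\in A_0\cap A_0^{-1}}h_0(\La_a)
 =|A_0\cap A_0^{-1}|\int h_0\,d\mu+o(\beta^2p)=o(\beta^2p).
\]
Since $A_1\subseteq A_0$, it follows that at least
$\beta^2p/5\ge p^{1-10/M}/20$ numerators satisfy
\begin{equation}\label{f:good}
 a\in A_1,\qquad\bar a\in A_1,\qquad W(\La_a)<L .
\end{equation}

\medskip
{\it The sum of all partial quotients.}
It remains to deduce \eqref{f:main} from \eqref{f:good}. For $0\le j<s$ put
$y_j=q_ja-k_jp$. The vectors $p^{-1/2}(q_j,y_j)$ are primitive in $\La_a$, the
numbers $|y_j|$ are distinct and nonzero, and $c_{j+1}\le p/(q_j|y_j|)$ by
\eqref{f:quality}. The indices with $c_{j+1}\le2$ contribute at most
$2s\le7L$ to $S(a)$. Put $\Sigma=12L\log M+L$. Every other index belongs to one
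of three classes.

(i) $q_j<t_1$. Since $a\in A_1$, these indices contribute at most $\Sigma$.
Those with $c_{j+1}>M$ contribute at most $L$.

(ii) $|y_j|<t_1$. For a suitable sign the vector $p^{-1/2}(|y_j|,\pm q_j)$ is
primitive in $\La_{\bar a}$. So there is a reduced fraction $k/|y_j|$ with
\[
 \Big|\frac{\bar a}p-\frac k{|y_j|}\Big|=\frac{q_j}{p|y_j|}\le\frac1{3y_j^2}.
\]
By Legendre's criterion it is a convergent to
$\bar a/p=[0;c_1',c_2',\dots]$, say the $i$--th one, and different $j$ give
different $i$. By \eqref{f:quality}, $c_{j+1}\le c'_{i+1}+2\le3c'_{i+1}$. Since
$\bar a\in A_1$, this class contributes at most $3\Sigma$. Its indices with
$c_{j+1}>M+2$ contribute at most $3L$.

(iii) $q_j,|y_j|\ge t_1$. As $q_j|y_j|\le p$, both coordinates of
$v=p^{-1/2}(q_j,y_j)$ are at most $Y$ in absolute value. Hence
$w(v)\ge\min\{2L,c_{j+1}\}$. Since $W(\La_a)<L$, this class contributes less
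than $L$.

Altogether $S(a)\le4\Sigma+8L\le50L\log M$, and the partial quotients exceeding
$M+2$ have sum at most $5L$. \hfill$\Box$

\section{Appendix}\label{sec:app}

Here we explain why the argument of \cite{Sh} cannot be used. Nothing above
depends on this section. The point is that bounding the outer partial quotients
does not suppress large partial quotients in the middle.

\begin{proposition}\label{p:critical}
Fix $\theta\in(0,1/20]$ and an integer $\tilde M\ge1$, and put
$\delta=\kappa\theta/10$. Let $B$ be the set of $a$ such that $a/p$ has a
partial quotient $c_{j+1}>\tilde M$ with
\[
 p^{1/2-\theta/2}\le q_j<p^{1/2-\theta/4}.
\]
Let $E$ and $A$ be $p^{2\theta}$--regular sets of size at least $p^{1-\delta}$.
Then, as $p\to\infty$,
\[
 |E\cap A^{-1}\cap B|\sim|E\cap A^{-1}|\sim\frac{|E||A|}p .
\]
\end{proposition}
\begin{proof}
Let $\mathcal B\subset(0,1)$ be the set of real numbers with the property that
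defines $B$. It is a union of $O(p^{1-\theta/2})$ intervals. The set
$\mathcal E=\bigcup_{a\in E}[a/p,(a+1)/p)$ is a union of $O(p^{1-2\theta})$
intervals.

Put $t=p^{1/2-\theta/2}$ and split $(0,1)$, up to a null set, into the
cylinders with $q_{j-1}<t\le q_j$. Each has length at most $p^{\theta-1}$, so
those containing a boundary point of $\mathcal E$ have total length
$O(p^{-\theta})$. Those with $q_j>tp^{\theta/8}$ have total length
$O(Lp^{-\theta/8})$, by \eqref{f:steps} and \eqref{f:tail}. In any other
cylinder, a point outside $\mathcal B$ has its next $n=\lfloor\sqrt L\rfloor$
partial quotients bounded by $\tilde M$, because
$(\tilde M+1)^nq_j<p^{1/2-\theta/4}$. By \eqref{f:tail} such points have
relative measure at most $(1-1/(\tilde M+1))^n=o(1)$. Therefore
\[
 |E\setminus B|\le o(|E|)+O(p^{1-\theta/9})=o(|E|).
\]
The sets $E\cap B$, $E$ and $A$ are $p^{\theta/3}$--regular, and
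$2\delta<\kappa\theta/3$. Now apply Corollary~\ref{c:bil}.
\end{proof}

We refer to the version of \cite{Sh} which contains Remark 9. In Section 5.4 of
that paper one takes $\eps<1/18$ and $M\gg1/\eps$, and puts $N=p^{2\eps}$. One
then considers a set $A$ of size $p^{1-O(1/M)}$ which is a union of
$O(pN^{-1/10})$ intervals. The conclusion, drawn from
\cite[Proposition 35]{Sh}, is that a positive proportion of $A\cap A^{-1}$ has
all partial quotients bounded by a constant $\tilde M$. Fix $\eps$, let $M$ be
large, and apply Proposition~\ref{p:critical} with $\theta=\eps/200$ and $E=A$.
We see that this proportion tends to zero, whatever the constant $\tilde M$ is.

The search for a single numerator in \cite[Section 6]{Sh} meets the same
obstacle. It supposes that every $a\in A\cap A^{-1}$ has a large partial
quotient in the middle. But the contradiction is derived only from a
consequence of this \cite[Assumption 22]{Sh}: that most subintervals of $A$ of
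length $N^{1/100}$ contain such an $a$. This consequence holds
unconditionally. Indeed, let $E$ be the union of the subintervals that miss
$A^{-1}\cap B$. Proposition~\ref{p:critical} gives $|E|<p^{1-\delta}$, which is
$o(|A|)$ for large $M$.

\begin{remark}
The error appears to lie in \cite[Lemma 32]{Sh}, which asserts that certain
three denominators $x,y,z$ satisfy no linear relation with coefficients bounded
by $C_1,C_2,C_3$. Take $y,z\asymp\sqrt p$ and $x\asymp\sqrt p\,N^\xi$; in the
application $1/20\le\xi<3/10$. The bounds chosen in
\cite[Proposition 35]{Sh} are then of the orders
\[
 N^{1/4-\xi/2},\qquad N^{7/20+\xi/2},\qquad N^{1/4+\xi/2}.
\]
The identity $d(y,z)x+d(z,x)y+d(x,y)z=0$ from \cite[Section 4.1]{Sh} has
coefficients of the smaller orders $N^{1/10}$, $N^{1/10+\xi}$, $N^{1/10+\xi}$.
The proofs of Theorems 6--8 of \cite{Sh} and the deduction of Zaremba's
conjecture in \cite{Zh} use this step. The results of \cite{MMS2} and the
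expansion theorems of \cite{Zh} do not.
\end{remark}

\end{document}
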